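\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hy}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\RA}{\mathsf A}
\newcommand{\St}{\mathsf S}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{Virtual specialness and change of cubulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cocompact cubulation of a virtually compact special group is virtually special. As an application, a cocompactly cubulated relatively hyperbolic group is virtually compact special exactly when its peripheral subgroups are. This removes the compatibility hypothesis from theorems of Reyes and of Groves and Manning. We also show that the convex subgroups of a cubulation of a virtually compact special group are determined by the cyclic ones, and deduce a conjecture of Fioravanti, Levcovitz and Sageev on right-angled Coxeter groups.
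\end{abstract}

\maketitle

\section{Introduction}

Special cube complexes, introduced by Haglund and Wise \cite{HW08}, are the source of many recent results on separability and finite covers. By a \emph{cubulation} of a group we mean a proper cocompact action on a CAT$(0)$ cube complex. A cubulation is \emph{virtually special} if some finite-index subgroup acts freely with special quotient, and a group is \emph{virtually compact special} if it has such a cubulation. Agol \cite{Agol} showed that all cubulations of hyperbolic groups are virtually special. Wise \cite{Wise} showed that fundamental groups of cusped finite-volume hyperbolic $3$--manifolds are virtually compact special, and Groves and Manning \cite[Theorem A]{GMwide} obtained this by proving that the cubulation of Cooper and Futer \cite{CF} is virtually special.

The extensions of these results to general relatively hyperbolic groups \cite{Reyes,GMspec} assume more than that the peripheral subgroups are virtually compact special. They require the cubulations which those subgroups inherit from the ambient group to be virtually special. The difficulty is that different cubulations of one group can have different convex subgroups, as happens already for $\mathbb Z^2$ and $F_2\times\mathbb Z$. Our main result, which has no hyperbolicity hypothesis, is that virtual specialness is unaffected by this.

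\begin{thmA}\label{t:main}
Suppose that $G$ is virtually compact special. Then every cubulation of $G$ is virtually special.
\end{thmA}

In particular, whether a compact non-positively curved cube complex has a special finite cover depends only on its fundamental group.

We give two applications. The first is the relative form of Agol's theorem, with a hypothesis which is necessary and which involves only the isomorphism types of the peripheral subgroups.

\begin{corA}\label{c:RH}
Suppose that $(G,\mathcal P)$ is relatively hyperbolic and that $G$ has a cubulation. The following are equivalent.
\begin{enumerate}
\item Each $P\in\mathcal P$ is virtually compact special.
\item $G$ is virtually compact special.
\item Every cubulation of $G$ is virtually special.
\end{enumerate}
\end{corA}

The second concerns coarse median structures. A subgroup is \emph{convex} in a cubulation if it acts cocompactly on a convex subcomplex. Two cubulations induce the same coarse median structure if and only if they have the same convex subgroups \cite[Theorem 2.17]{FLS}.

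\begin{thmA}\label{t:median}
If two cubulations of a virtually compact special group have the same convex cyclic subgroups, then they have the same convex subgroups.
\end{thmA}

The following was conjectured by Fioravanti, Levcovitz and Sageev \cite{FLS}. Mangioni \cite{Mangioni} has shown that it fails for coarse medians which do not come from cubulations.

\begin{corA}\label{c:RACG}
A cubical coarse median structure on a right-angled Coxeter group is determined by its restrictions to the maximal virtually abelian parabolic subgroups. There are only finitely many such structures.
\end{corA}

\subsection{On earlier work}

The strongest previous generalization of \cite[Theorem A]{GMwide} that we know is the following theorem of Reyes \cite[Theorem 1.2]{Reyes}, which was proved in a different way by Groves and Manning \cite[Theorem A]{GMspec}.

\begin{theorem}\label{t:Reyes}
Let $(G,\mathcal P)$ be relatively hyperbolic and cubulated by $X$. If each $P\in\mathcal P$ acts cocompactly and virtually specially on a convex subcomplex of $X$, then the action of $G$ on $X$ is virtually special.
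\end{theorem}

This gives Theorem \ref{t:main} for groups hyperbolic relative to virtually abelian subgroups. The case of groups with a unique cubical coarse median structure follows from Theorem \ref{t:criterion} below. Those groups include the twistless right-angled Artin groups and many right-angled Coxeter groups \cite{FLS}.

Our proof of Theorem \ref{t:main} uses neither Agol's theorem nor Dehn filling, but it borrows several ideas. The use of the cubical flat torus theorem to find subgroups convex in every cubulation comes from \cite{FLS}. The functions in Section \ref{s:coords} are modeled on the projections of hierarchically hyperbolic spaces \cite{BHS}. Enlarging a subgroup by high powers of elements is familiar from the relatively hyperbolic setting \cite{MMP,GMspec}, and our treatment of double cosets adapts the shortening argument of \cite[Proposition 6.2]{GMwide}.

Compactness of the special complex is used throughout. We do not know whether Theorem \ref{t:main} holds when $G$ is only assumed to embed virtually in a right-angled Artin group.

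\subsection{Outline}

We compare an arbitrary cubulation $X$ with a special one $Y$. Section \ref{s:background} contains background. In Section \ref{s:sat} we define saturated subgroups. In Section \ref{s:coords} we introduce functions which measure progress in $Y$. In Section \ref{s:properties} we control these functions along geodesics of $X$, and conclude that a saturated subgroup which is convex in $X$ is convex in $Y$. In Section \ref{s:exist} we approximate every convex subgroup of $X$ by saturated ones. Theorem \ref{t:main} and Corollary \ref{c:RH} are proved in Section \ref{s:VS}, and Theorem \ref{t:median} and Corollary \ref{c:RACG} in Section \ref{s:median}.

\section{Background}\label{s:background}

\subsection{Convexity}

Points of CAT$(0)$ cube complexes are vertices, and distances are combinatorial, unless we say otherwise. The interval $[x,y]$ is the union of the geodesics from $x$ to $y$. For a convex subcomplex $C$, let $\Hy(C)$ be the set of hyperplanes crossing $C$ and let $\pi_C$ be the nearest point projection. A geodesic from $\pi_C(x)$ to $x$ is said to \emph{leave} $C$. We use the following standard facts freely (see for example \cite[\S2]{BHS}).

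A hyperplane separates $x$ from $\pi_C(x)$ if and only if it separates $x$ from $C$. It separates $\pi_C(x)$ from $\pi_C(y)$ if and only if it crosses $C$ and separates $x$ from $y$. If $D$ is also convex, then $\pi_C(D)$ is convex, its points are at distance $d(C,D)$ from $D$, and $\pi_C\pi_D\pi_C=\pi_C$ on $D$. Either some hyperplane separates $C$ from $D$, or $\pi_C(D)=C\cap D$. The union of the convex subcomplexes with the same hyperplanes as $C$ is a convex product $C\times C^\perp$.

Let $G$ be cubulated by $X$. A subgroup $H$ is \emph{$X$--convex} if it acts cocompactly on a convex subcomplex, called a \emph{core}. This property is invariant under commensurability and under subdivision of $X$. Any bounded neighborhood of a core lies in a core, and an $X$--convex subgroup has a core inside each convex subcomplex which it preserves. If cores of $H$ and $K$ meet, their intersection is a core of $H\cap K$. See \cite[\S2]{Reyes}.

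\begin{theorem}\label{t:criterion}
A cubulation $X$ of a torsion-free group $G$ is virtually special if and only if $HK$ is separable in $G$ for all $X$--convex subgroups $H$ and $K$.
\end{theorem}

Sufficiency is due to Haglund and Wise \cite[Corollary 4.3]{HW10}, who only need hyperplane stabilizers. Necessity is \cite[Theorem A.1]{Reyes}.

\begin{theorem}[{\cite[Theorem 3.6]{WW}}]\label{t:WW}
Let $G$ be cubulated by $X$, and let $A\cong\mathbb Z^p$ be a subgroup which is not virtually contained in a free abelian subgroup of higher rank. Then $A$ has a core which is a product of $p$ cube complexes, each quasi-isometric to a line.
\end{theorem}

\subsection{Standing assumptions}

Until the end of Section \ref{s:exist}, $G$ is an infinite group acting freely and cocompactly on CAT$(0)$ cube complexes $X$ and $Y$, and $G\backslash Y$ is special. Thus $G$ is a subgroup of a right-angled Artin group $\RA_\Gamma$ with $\Gamma$ finite, and $Y$ is a convex subcomplex of the universal cover of the Salvetti complex \cite{HW08}. Hyperplanes of $Y$ are labeled by vertices of $\Gamma$, and transverse hyperplanes have adjacent labels. Let $V$ be the number of $G$--orbits of oriented edges of $Y$. After subdividing $X$, every nontrivial element has a combinatorial axis in both complexes \cite{Haglund}.

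Fix an equivariant quasi-isometry $x\mapsto\bar x$ from $X$ to $Y$. We use it to evaluate functions on $Y$ at points of $X$, and to measure distances between subsets of $X$ and of $Y$. The letter $c$ denotes a positive constant which may change from line to line. Both $c$ and the constants in $O(\cdot)$ depend only on the two actions and on choices made once and for all.

We write $Z(\cdot)$ for centralizers in $G$. Two elements of $\RA_\Gamma$ either commute or generate a free group of rank two \cite{Baudisch}. Hence centralizers are closed under taking roots, $Z(Q')=Z(Q)$ whenever $Q'$ has finite index in $Q$, and distinct conjugates of an element never commute. Let $A(g)=Z(Z(g))$. This is the intersection of the maximal abelian subgroups containing $g$.

For $y\in Y$ and a set $\Delta$ of vertices of $\Gamma$, put
\[ Y(y,\Delta)=Y\cap y\RA_\Delta,\qquad G(y,\Delta)=G\cap y\RA_\Delta y^{-1}. \]
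We call $G(y,\Delta)$ \emph{parabolic}. It is closed under taking roots and has core $Y(y,\Delta)$. There are finitely many $G$--orbits of pairs $(y,\Delta)$. If $\Delta^\perp$ is the set of vertices adjacent to all of $\Delta$, then
\[ Y(y,\Delta\cup\Delta^\perp)=Y(y,\Delta)\times Y(y,\Delta^\perp). \]
Call $\Delta$ \emph{irreducible} if it is nonempty and not a join. Call $h\in G(y,\Delta)$ \emph{full} if every label in $\Delta$ occurs on its axis. Servatius' centralizer theorem \cite{Servatius} and the description of parabolic closures \cite[\S3]{AM} give the following.

\begin{lemma}\label{l:Servatius}
Let $\Delta$ be irreducible, let $h\in G(y,\Delta)$ be full, and let $h_0$ generate the maximal cyclic subgroup of $\RA_\Gamma$ containing $h$. Let $k\ne0$ and $q\in y\RA_{\Delta^\perp}y^{-1}$. Then the centralizer of $h_0^kq$ lies in $\langle h_0\rangle\times y\RA_{\Delta^\perp}y^{-1}$, and any parabolic subgroup containing $h_0^kq$ contains $G(y,\Delta)$.
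\end{lemma}

The next lemma should be compared with \cite[\S2]{FLS}.

\begin{lemma}\label{l:product}
\leavevmode
\begin{enumerate}
\item Let $Q$ be $X$--convex and let $P\le Z(Q)$ be finitely generated. Then $P$ and $Q$ preserve a convex subcomplex $E\times F$ of $X$, acting on each factor, and a finite-index subgroup $Q'\le Q$ acts cocompactly on $E$ and trivially on $F$.
\item Centralizers of finitely generated subgroups are $X$--convex.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $E$ be a minimal core of $Q$. For $p\in P$, the minimal cores $E$ and $pE$ project onto each other, so $\Hy(pE)=\Hy(E)$. Thus $P$ and $Q$ act on $E\times E^\perp$. Write $E=E\times\{*\}$, and let $F$ be the convex hull of $P*$ in $E^\perp$. The group $Q$ fixes $P*$ pointwise. Since $P$ is finitely generated, each hyperplane of $F$ separates two points of $P*$ a bounded distance apart. The $Q$--orbits of halfspaces of $F$ therefore have bounded size. As $Q$ is finitely generated, a finite-index subgroup preserves all these halfspaces, and so fixes $F$.

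(2) Recall that abelian subgroups of $G$ are finitely generated. Also, for a finite set $S\subset G$ the group $Z(S)$ is finitely generated, and acts cocompactly on the set of points which $S$ moves by at most a given amount \cite[II.7, III.$\Gamma$.4]{BH}.

Maximal abelian subgroups satisfy the hypothesis of Theorem \ref{t:WW}, so they are $X$--convex. They are closed under roots, so $Q=A(g)$ is an intersection of finitely many of them, and is $X$--convex. Apply (1) with $P=Z(g)$. For $q\in E$, the generators of $Q'$ move the points of $\{q\}\times F$ by a constant amount. So $Z(Q')=Z(g)$, which contains $Q'$, acts cocompactly on $E\times F$. The general case follows by taking intersections.
\end{proof}

\section{Saturated subgroups}\label{s:sat}

Choose a generator of each maximal cyclic subgroup of $G$, in a conjugation-invariant way. Such a generator $a$ is \emph{$X$--simple} if $\langle a\rangle$ is $X$--convex. In that case the convex hull $E_a$ of an axis is a core of $\langle a\rangle$. Put $\Hy(a)=\Hy(E_a)$. Each hyperplane in $\Hy(a)$ has a \emph{positive} side, which some positive power of $a$ maps properly into itself. These hyperplanes therefore cross every convex subcomplex invariant under a nontrivial power of $a$. In particular $\Hy(a)$ is independent of the axis, and is preserved by $Z(a)$.

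Let $\Xi_a(x)$ be the signed number of hyperplanes in $\Hy(a)$ separating a basepoint from $x$, divided by the translation length $\ell(a)$. Every point of $E_a$ is close to the axis. So the number of hyperplanes in $\Hy(a)$ separating $x$ from $x'$ is $\ell(a)|\Xi_a(x)-\Xi_a(x')|$, up to an error depending only on the conjugacy class of $a$. Likewise, a bound on the variation of $\Xi_a$ on a set bounds the number of hyperplanes in $\Hy(a)$ which separate points of that set.

\begin{lemma}\label{l:components}
The $X$--simple elements of a maximal abelian subgroup $A$ form a basis of $A\otimes\mathbb Q$. For $h\in A$ write $h=\sum_a\psi_a(h)a$ in this basis, and put $\psi_a(h)=0$ for $X$--simple $a\notin A$. Then $\psi_a(h)$ is independent of $A$, and:
\begin{enumerate}
\item If $\psi_a(h)\ne0$, then every $X$--convex subgroup containing $h$ contains a nontrivial power of $a$. In particular $a\in A(h)$, so $Z(h)\le Z(a)$.
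\item For $h\in Z(a)$ we have $\Xi_a(hx)=\Xi_a(x)+\psi_a(h)$. In particular $\psi_a$ is a homomorphism on $Z(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_1\times\dots\times C_p$ be the core given by Theorem \ref{t:WW}. A finite-index subgroup $A'\le A$ preserves the factors and their ends. The signed translation lengths on the factors are rational \cite{Haglund}, and by properness they define an injective homomorphism $A'\to\mathbb Q^p$. So for each $i$ some element of $A'$ translates along $C_i$ and has bounded orbits in the other factors. It generates an $X$--convex subgroup, and so is a power of an $X$--simple element $a_i\in A$. The $a_i$ form a basis.

Suppose that $h\in A$ has nonzero $a_i$--coefficient and lies in an $X$--convex subgroup $H$. Then $H\cap A'$ has a core inside $\prod C_j$. This core is a product, and its $i$th factor is coarsely dense in $C_i$. So an orbit of $\langle a_i\rangle$ stays near an orbit of $H$, and a power of $a_i$ lies in $H$. Taking $H$ cyclic shows that $A$ has no other $X$--simple elements. Taking $H=A(h)$ gives independence of $A$ and finishes (1).

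For (2), the difference $\Xi_a(hx)-\Xi_a(x)$ is independent of $x$ and defines a homomorphism on $Z(a)$. Choose $A$ containing $h$ and $a=a_i$. The hyperplanes of $\Hy(a)$ come from $C_i$, so this homomorphism is $1$ on $a_i$ and $0$ on the other $a_j$.
\end{proof}

Lemmas \ref{l:product} and \ref{l:components} apply also to $Y$. For a $Y$--simple element $s$, we write $\Hy_Y(s)$, $\varphi_s$ and $\Phi_s$ for the analogs of $\Hy(a)$, $\psi_a$ and $\Xi_a$.

\begin{definition}
A \emph{singular} subgroup is an abelian subgroup of the form $Z(K)$ with $K$ parabolic. Let $\cA$ be the set of $X$--simple elements of singular subgroups, and let $\cS$ be the set of $Y$--simple elements of singular subgroups.
\end{definition}

Both $\cA$ and $\cS$ are finite unions of conjugacy classes. A singular subgroup containing $g$ contains $A(g)$. So if $s\in\cS$ and $\psi_a(s)\ne0$ then $a\in\cA$, and similarly with the roles exchanged.

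\begin{definition}
For $H\le G$, let $\Sigma(H)$ be the set of $s\in\cS$ so that $\varphi_s$ is not identically zero on $H$. We say $H$ is \emph{saturated} if it contains a nontrivial power of each element of $\Sigma(H)$.
\end{definition}

\begin{example}
Let $G=\langle b,d\rangle\times\langle z\rangle=F_2\times\mathbb Z$ with its standard cubulation $Y$. Twisting by an automorphism gives a cubulation $X$ in which $H=\langle bz,d\rangle$ is a hyperplane stabilizer. This subgroup is not $Y$--convex, and it is not saturated since $\varphi_z(bz)=1$. It is, however, the intersection of the saturated subgroups $\langle H,z^N\rangle$.
\end{example}

\section{Coordinates and ladders}\label{s:coords}

Say that a function $f\colon Y\to\mathbb R$ \emph{contracts to} a convex subcomplex $R$ if it is $O(1)$--Lipschitz, satisfies $f=f\circ\pi_R$, and varies by $O(1)$ on each halfspace disjoint from $R$. Then $[y,y']$ meets $R$ whenever $|f(y)-f(y')|$ is large enough.

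\begin{lemma}\label{l:log}
Suppose that $f$ contracts to $R$, and that $R$ lies in an $O(1)$--neighborhood of a convex subcomplex $D\subseteq X$. Then for $x\in X$,
\[ |f(x)-f(\pi_D(x))|=O(\log(2+d(x,D))). \]
\end{lemma}

\begin{proof}
If $\gamma$ leaves $D$, then $\gamma(i)$ is at distance at least $i/c-c$ from $R$. So there is $\epsilon>0$ for which the interval $[\bar\gamma(i),\bar\gamma(j)]$ misses $R$ whenever $i$ is large and $i\le j\le(1+\epsilon)i$. Now sum over a geometric progression.
\end{proof}

\subsection{Coordinates}

For $g\in\cA\cup\cS$ choose cores $X_g\subseteq X$ and $Y_g\subseteq Y$ of $Z(g)$, equivariantly under conjugation. We require $Y_g$ to contain the $(V+1)$--neighborhood of another core $Y_g'$.

For $a\in\cA$ choose a function $\Psi_a$ on $Y_a$ with $\Psi_a(hy)=\Psi_a(y)+\psi_a(h)$ for all $h\in Z(a)$, and extend it to $Y$ by projection. Make these choices equivariantly up to additive constants. The difference $\Psi_a-\Xi_a$ is $Z(a)$--invariant, so we may normalize it to be $O(1)$ on $X_a$.

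A \emph{coordinate} is a triple $(g,\theta,\Theta)$ of the form $(a,\psi_a,\Psi_a)$ with $a\in\cA$, or $(s,\varphi_s,\Phi_s)$ with $s\in\cS$.

\begin{lemma}\label{l:coord}
Let $(g,\theta,\Theta)$ be a coordinate.
\begin{enumerate}
\item $\Theta$ contracts to $Y_g$.
\item Let $C\subseteq Y$ be a core of $K$, and suppose $\theta$ vanishes on $K$. Then the variation of $\Theta$ on $C$ is bounded in terms of the $G$--orbit of $(K,C)$ alone.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Any halfspace disjoint from $Y_g$ lies in one which is disjoint from $Y_g$ and is bounded by a hyperplane $u$ whose carrier $N(u)$ meets $Y_g$. The larger halfspace projects to $N(u)\cap Y_g$, a core of $\Stab(u)\cap Z(g)$. There are finitely many orbits of pairs $(g,u)$, so it suffices to show that $\theta(h)=0$ for $h\in\Stab(u)\cap Z(g)$.

Take a shortest path $\beta$ from a point $y\in Y_g'$ to $N(u)$. It has length at least $V$. The hyperplanes separating $y$ from $hy$ cross both $Y_g'$ and $N(u)$, so they are transverse to all those crossed by $\beta$. Thus $y^{-1}hy$ commutes with every label on $\beta$. Two vertices of $\beta$ differ by some $k\in G$, and it follows that $k$ commutes with $h$. But $k\notin Z(g)$, since these vertices are at different distances from $Y_g'$. So $\theta(h)=0$ by Lemma \ref{l:components}(1).

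(2) If $C$ misses $Y_g$, use (1). There are finitely many $K$--conjugacy classes of $g$ for which $C$ meets $Y_g$. For each of them, $\pi_{Y_g}(C)=C\cap Y_g$ is a core of $K\cap Z(g)$, and this group preserves $\Theta$.
\end{proof}

Since $\Xi_a=\Xi_a\circ\pi_{X_a}$, Lemma \ref{l:log} now gives
\begin{equation}\label{e:log}
\Psi_a(x)-\Xi_a(x)=O(\log(2+d(x,X_a))).
\end{equation}

\subsection{Ladders}

\begin{definition}
Suppose that $\Delta$ is irreducible and $G(z,\Delta)$ is non-abelian. A \emph{ladder} of type $(z,\Delta)$ is a chain of halfspaces $\fu_1\supsetneq\dots\supsetneq\fu_m$ of $Y$, with $m>V$, so that:
\begin{enumerate}
\item the bounding hyperplanes, called \emph{rungs}, cross $Y(z,\Delta)$; and
\item every label in $\Delta$ occurs among the hyperplanes separating any two consecutive rungs.
\end{enumerate}
Its \emph{height function} is $f(y)=\#\{i\mid y\in\fu_i\}$. The ladder \emph{runs from $y$ to $y'$} if $f(y)=0$ and $f(y')=m$.
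\end{definition}

Given a ladder of type $(z,\Delta)$, we write
\[ P=G(z,\Delta),\qquad Q=G(z,\Delta^\perp),\qquad N=Y(z,\Delta)\times Y(z,\Delta^\perp). \]
The copies of $Y(z,\Delta^\perp)$ in $N$ are its \emph{fibers}.

The following observation does not need $P$ to be non-abelian. Among oriented edges of $Y(z,\Delta)$ entering $\fu_1,\dots,\fu_m$, two lie in the same $G$--orbit. So some $h\in P$ has $h\fu_i=\fu_j$ with $i<j$. Any such $h$ is full, since its axis crosses all hyperplanes between these two rungs.

\begin{lemma}\label{l:ladder}
For any ladder the following hold.
\begin{enumerate}
\item $Q=Z(P)$. In particular $Q$ is $X$--convex.
\item A hyperplane transverse to two rungs crosses the fibers of $N$.
\item Let $R\subseteq N$ be a convex union of fibers which is crossed by every rung. Then any convex subcomplex crossed by two rungs meets $R$. In particular $f$ contracts to $R$.
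\item If $a\in\cA\smallsetminus Q$, then $f$ varies by $O(1)$ on $Y_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma \ref{l:Servatius} to a full element of $P$. Every element of $Z(P)$ has the form $h_0^kq$. If $k\ne0$ then $P\le\langle h_0\rangle$, which is not the case.

(2) Such a hyperplane $v$ is transverse to all hyperplanes between the two rungs, so its label is in $\Delta^\perp$. It remains to show that $v$ crosses $N$. If not, some hyperplane $v'$, dual to an edge with exactly one endpoint in $N$, equals $v$ or separates $v$ from $N$. Then $v'$ is also transverse to both rungs. Its label is in $\Delta^\perp$, so the edge lies in $N$, a contradiction.

(3) A hyperplane separating the subcomplex from $R$ would be transverse to two rungs, and so would cross $R$ by (2).

(4) Suppose that $Y_a$ is crossed by at least two rungs, and by more rungs than it has $Z(a)$--orbits of oriented edges. Then $Y_a\cap N$ is a nonempty product, so these rungs all cross $Y_a\cap Y(z',\Delta)$ for a single $z'\in N$. As above, we find a full element $h\in Z(a)\cap P$. Thus $a=h_0^kq$ as in Lemma \ref{l:Servatius}, and $k\neq0$ because $a\notin Q$.

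Choose a parabolic subgroup $K$ with $Z(K)$ abelian and $a\in Z(K)$. Then $K\le\langle h_0\rangle\times z\RA_{\Delta^\perp}z^{-1}$. If $K$ lies in the second factor, then $P\le Z(K)$. Otherwise Lemma \ref{l:Servatius} gives $P\le K$, and so $P\le\langle h_0\rangle$. In both cases $P$ is abelian, a contradiction.
\end{proof}

Ladders and coordinates together detect large distances. Put $\delta=1/(6|\Gamma|)$.

\begin{lemma}\label{l:dichotomy}
Let $x_0,y\in X$, with $T=d(x_0,y)$ sufficiently large. Then one of the following holds.
\begin{enumerate}
\item[(a)] A ladder with at least $T^\delta$ rungs runs from $x_0$ to $y$.
\item[(b)] There are $s\in\cS$ and $a\in\cA$ with $\psi_a(s)\ne0$ so that $|\Phi_s(y)-\Phi_s(x_0)|\ge T^\delta$, at least $T^\delta$ hyperplanes in $\Hy(a)$ separate $x_0$ from $y$, and $d(x_0,X_a)=O(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (a) fails, and let $k=\lceil T^\delta\rceil>V$. A \emph{piece} is either an edge, or a geodesic in some $Y(z,\Delta)$ with $G(z,\Delta)=\langle s\rangle$ and $s\in\cS$. Consider a subpath of a geodesic from $\bar x_0$ to $\bar y$, which starts at $z$ and has label set $\Delta$. We claim that it can be replaced by a geodesic made of at most $(ck)^{|\Delta|}$ pieces.

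We induct on $|\Delta|$. If $\Delta$ is a join, shuffle the labels from one factor to the front and apply induction. If $\Delta$ is irreducible, successively cut off minimal initial segments using every label in $\Delta$, and call these blocks. What remains at the end uses fewer labels, and so does each block once its last edge is removed. So we are done by induction unless there are at least $3|\Gamma|k$ blocks.

In that case, take a closed walk of length at most $2|\Delta|$ through all vertices of the complement graph of $\Delta$ (a constant walk if $|\Delta|=1$). Pick one hyperplane from each block, so that the labels follow this walk periodically. Consecutive picks are disjoint, so they form a chain. It contains $k$ hyperplanes satisfying conditions (1) and (2) for a ladder. Since (a) fails, $G(z,\Delta)$ is abelian. It contains a full element, so by Lemma \ref{l:Servatius} it is $\langle s\rangle$ for some $Y$--simple $s$. The parabolic subgroup $K=G(z,\Delta\cup\Delta^\perp)$ normalizes $\langle s\rangle$, hence centralizes it, and $K$ contains $Z(s)$ by Lemma \ref{l:Servatius}. So $Z(K)=A(s)$ is singular and $s\in\cS$. The subpath is then a single piece, and the claim is proved.

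We obtain a geodesic from $\bar x_0$ to $\bar y$ with $L=O(T^{1/6})$ pieces. A piece associated to $s$ goes from some point $z$ to within $O(1)$ of $s^nz$, for some $n$. By Lemma \ref{l:coord}(2) and equivariance, each coordinate $\Theta$ changes by $n\theta(s)+O(1)$ along it. Let $n_s$ be the sum of these exponents over all pieces associated to $s$, and let $m_a=\sum_s\psi_a(s)n_s$. Then
\[ \Phi_s(y)-\Phi_s(x_0)=n_s+O(L),\qquad \Psi_a(y)-\Psi_a(x_0)=m_a+O(L). \]
Expanding $s'=\sum_a\psi_a(s')a$ shows that $\sum_a\varphi_s(a)\psi_a(s')$ is $1$ if $s=s'$ and $0$ otherwise. Therefore $n_s=\sum_a\varphi_s(a)m_a$. The coefficients $\psi_a(s)$ and $\varphi_s(a)$ are uniformly bounded, and only $O(L)$ of the numbers $n_s$ and $m_a$ are nonzero.

Some piece has length at least $T/(cL)$. If it is associated to $s_0$, then the whole geodesic crosses at least $T/(cL)$ hyperplanes in $\Hy_Y(s_0)$, and so $|n_{s_0}|\ge T/(cL)$. Hence $|m_a|\ge T/(cL^2)$ for some $a$, and then $|n_s|\ge T/(cL^3)$ for some $s$ with $\psi_a(s)\ne0$. Thus $\Psi_a$ and $\Phi_s$ both change by at least $T^{1/2}/c$. In particular $[\bar x_0,\bar y]$ meets $Y_a$, so $d(x_0,X_a)=O(T)$. By \eqref{e:log}, $\Xi_a$ also changes by at least $T^{1/2}/c$, and (b) follows.
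\end{proof}

\section{Properties of convex and saturated subgroups}\label{s:properties}

The logarithmic errors above allow a geodesic of $X$ to spiral slowly in $Y$. In this section we rule that out, by showing that control at a large scale implies control at a smaller one.

For an integer $T$ and $n\in\mathbb N\cup\{\infty\}$, let $\St(T,n)$ be the following statement.

\begin{quote}
Let $D\subseteq X$ and $R\subseteq Y$ be convex subcomplexes at Hausdorff distance at most $T^{\delta/2}$. Let $x,y\in X$ and $x_0=\pi_D(y)$ satisfy $d(x_0,y)=T$, $y\in[x_0,x]$ and $d(x_0,x)\le n$. Then $\pi_R(\bar x)$ and $\pi_R(\bar y)$ both lie in $\pi_R(W)$, where $W$ is either a halfspace disjoint from $R$, or $Y_a$ for some $a\in\cA$ with $\Hy(a)\not\subseteq\Hy(D)$.
\end{quote}

If $(g,\theta,\Theta)$ is a coordinate and $(D,R)=(X_g,Y_g)$, then this conclusion implies
\begin{equation}\label{e:W}
\Theta(x)-\Theta(y)=O(1).
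\end{equation}
For a halfspace $W$ this is Lemma \ref{l:coord}(1). If $W=Y_a$, then $a\notin Z(g)$. So $\theta$ vanishes on $Z(a)$ by Lemma \ref{l:components}(1), and Lemma \ref{l:coord}(2) applies.

Put $\kappa=4/\delta$, an integer. We stress that no constant below depends on $T$ or $n$.

\begin{lemma}\label{l:down}
There is $c_1$ so that, for $T$ sufficiently large and $n\ge T$, the statement $\St(T^\kappa,c_1n)$ implies the following.
\begin{enumerate}
\item If $a\in\cA$ and $d(x,X_a)\le n$, then $\Psi_a(x)-\Xi_a(x)=O(\log T)$.
\item Let $y\in[x_0,x]$ in $X$, with $d(x_0,y)=T$ and $d(x_0,x)\le n$. If a ladder with $m$ rungs runs from $x_0$ to $y$, then $f(x)\ge m-O(\log T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $d(x,X_a)\le T^\kappa$, use \eqref{e:log}. Otherwise let $y\in[\pi_{X_a}(x),x]$ be at distance $T^\kappa$ from $X_a$. Then $\Xi_a(x)=\Xi_a(y)$, and $\Psi_a(x)=\Psi_a(y)+O(1)$ by \eqref{e:W}. Now use \eqref{e:log} at $y$.

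(2) Let $P$, $Q$ and $N$ be associated to the ladder, and let $M=E\times F\subseteq X$ be given by Lemma \ref{l:product}(1). There are finitely many orbits of types of ladder. So we may assume that each fiber of $N$ is at Hausdorff distance $O(1)$ from some $E\times\{p\}$. Since $f$ is $Q$--invariant, it varies by $O(1)$ on every $E\times\{p\}$.

Let $p_0$ and $p_1$ be the $F$--coordinates of $\pi_M(x_0)$ and $\pi_M(y)$, and write $\pi_M(x)=(q,p_2)$. Then $p_1\in[p_0,p_2]$. So there is a geodesic $\gamma$ through
\[ (q,p_0),\quad (q,p_1),\quad (q,p_2),\quad x \]
in this order. It crosses no hyperplane of $E$, and so it leaves $D=E\times\{p_0\}$. It reaches $(q,p_1)$ at a time $\tau\le T$. The interval $[\bar x_0,\bar y]$ meets $N$, so $x_0$ and $y$ are within $O(T)$ of $M$. Hence $\gamma$ has length $O(n)$, and Lemma \ref{l:log} gives
\begin{equation}\label{e:ends}
f(\gamma(0))=O(\log T),\qquad f(\gamma(\tau))=m-O(\log T).
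\end{equation}

We claim that for $l\ge\tau$,
\begin{equation}\label{e:back}
b:=f(\gamma(\tau))-\max\{f(\gamma(0)),f(\gamma(l))\}\le c\log(2+l).
\end{equation}
Fix an integer $K=O(1)$ so that $f$ changes by at most $K-2$ along an edge of $X$. For $1\le r\le b/K$, let $i_r$ be the last time before $\tau$, and $l_r$ the first time after $\tau$, at which $f\circ\gamma\le f(\gamma(\tau))-Kr$. When $r+1\le b/K$, there are two rungs which cross both of the intervals
\[ [\bar\gamma(i_{r+1}),\bar\gamma(i_r)]\quad\text{and}\quad[\bar\gamma(l_r),\bar\gamma(l_{r+1})]. \]
By Lemma \ref{l:ladder}, both intervals meet $N$, and any hyperplane separating their intersections with $N$ crosses the fibers. So they meet a common fiber, which is close to some $E'=E\times\{p\}$. No hyperplane crossed by $\gamma$ crosses $E'$, and therefore
\begin{align*}
l_r-i_r&\le d(\gamma(i_r),E')+d(\gamma(l_r),E')\\
&\le c\big((i_r-i_{r+1})+(l_{r+1}-l_r)\big).
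\end{align*}
Thus $l_r-i_r$ grows exponentially with $r$. As $l_r-i_r\le l$, this proves \eqref{e:back}.

From \eqref{e:ends}, \eqref{e:back} and $f\geq 0$ we get $f(\gamma(l))\ge m-O(\log T)$ for $\tau\le l\le T^\kappa$. We are done unless $\gamma$ is longer than $T^\kappa$.

In that case let $R$ be the union of the fibers of $N$ which meet $[\bar x_0,\bar y]$. It is convex and is crossed by every rung. Both $R$ and $D$ are at Hausdorff distance $O(T)$ from the orbit $Qx_0$, while $(T^\kappa)^{\delta/2}=T^2$. So $\St(T^\kappa,c_1n)$ applies to $D$, $R$ and the points $x$ and $\gamma(T^\kappa)$, for a suitable $c_1$. If the resulting $W$ is $Y_a$, then no nontrivial power of $a$ preserves $D$, so $a\notin Q$. In either case $f$ varies by $O(1)$ on $W$, by Lemma \ref{l:ladder}. Hence $f(x)=f(\gamma(T^\kappa))+O(1)$.
\end{proof}

\begin{proposition}\label{p:S}
For all sufficiently large $T$, the statement $\St(T,\infty)$ holds. Hence so do the conclusions of Lemma \ref{l:down}, with $n=\infty$.
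\end{proposition}

\begin{proof}
We find $c_2$ so that $\St(T^\kappa,c_2n)$ implies $\St(T,n)$ for all large $T$ and all finite $n$. This suffices, since $\St(T^{\kappa^j},c_2^jn)$ is vacuous once $T^{\kappa^j}>c_2^jn$.

We may assume $n\ge T$. Choose $c_2$ so that the conclusions of Lemma \ref{l:down} are available for the distances below, all of which are $O(n)$. Let $D,R,x_0,y,x$ be as in $\St(T,n)$, and apply Lemma \ref{l:dichotomy} to $x_0$ and $y$.

\smallskip
\textbf{Case (a):} A ladder with $m\ge T^\delta$ rungs runs from $x_0$ to $y$.

By Lemma \ref{l:down}(2), $f(x)\ge m-O(\log T)$. Let $z=\pi_R(\bar y)$, and choose $z'\in D$ within $T^{\delta/2}$ of $z$. Then $x_0\in[y,z']$ and $d(y,z')=O(T)$. Applying Lemma \ref{l:down}(2) to the reversed ladder gives $f(z')=O(\log T)$, so $f(z)=O(T^{\delta/2})$. The halfspace $W=\fu_{\lceil m/2\rceil}$ therefore contains $\bar x$ and $\bar y$ but not $z$. Since $z=\pi_R(\bar y)$, it is disjoint from $R$.

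\smallskip
\textbf{Case (b):} At least $T^\delta$ hyperplanes in $\Hy(a)$ separate $x_0$ from $y$, and $d(x_0,X_a)=O(T)$.

These hyperplanes separate $D$ from $x$. In particular $\Hy(a)\not\subseteq\Hy(D)$. Let $z=\pi_R(\bar x)$ and $z_1=\pi_R\pi_{Y_a}(z)$. Then $\Psi_a(z_1)=\Psi_a(z)$ and $d(z_1,Y_a)=d(R,Y_a)=O(T)$. Choose $z'\in D$ within $T^{\delta/2}$ of $z_1$. We have $|\Xi_a(x)-\Xi_a(z')|\ge T^\delta/c$, so Lemma \ref{l:down}(1) gives
\[ |\Psi_a(x)-\Psi_a(z)|\ge T^\delta/c-O(T^{\delta/2}). \]
Hence $[\bar x,z]$ meets $Y_a$. Every point of this interval projects to $z$ in $R$, so $z\in\pi_R(Y_a)$. The same argument applies with $y$ in place of $x$, and we take $W=Y_a$.
\end{proof}

Fixing one large value $T_0$, we conclude that $\Psi_a-\Xi_a=O(1)$ on all of $X$. Now suppose that $C\subseteq X$ is convex and $d(C,X_g)\ge T_0$. Let $y$ be at distance $T_0$ from $X_g$ on a shortest path from $X_g$ to $C$. Then $y\in[\pi_{X_g}(y),x]$ for every $x\in C$, so \eqref{e:W} applies. We now enlarge the cores $X_g$ equivariantly to contain the $T_0$--neighborhoods of the old ones, and obtain the following.

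\begin{corollary}\label{c:BGI}
For each coordinate $(g,\theta,\Theta)$, the function $\Theta$ varies by $O(1)$ on any convex subcomplex of $X$ disjoint from $X_g$.
\end{corollary}

\begin{corollary}\label{c:finite}
Let $C\subseteq X$ be a core of $H$.
\begin{enumerate}
\item There are finitely many $H$--conjugacy classes of coordinates for which $\theta$ is not identically zero on $H$. The remaining coordinates have uniformly bounded variation on $C$.
\item There are $L,n\ge1$ so that $a^n\in H$ whenever $a\in\cA$ and at least $L$ hyperplanes in $\Hy(a)$ cross $C$.
\end{enumerate}
\end{corollary}

\begin{proof}
There are finitely many $H$--conjugacy classes of $g$ for which $X_g$ meets $C$. For all other $g$, Corollary \ref{c:BGI} bounds the variation of $\Theta$ on $C$, and this forces $\theta$ to vanish on $H$.

Suppose that $X_g$ meets $C$ and $\theta$ vanishes on $H$. Then $\Theta$ is bounded on $C\cap X_g$, which is a core of $H\cap Z(g)$. For $x\in C\smallsetminus X_g$, apply Corollary \ref{c:BGI} to $[x,x']$, where $x'$ is the penultimate vertex on a geodesic from $x$ to $\pi_{X_g}(x)\in C\cap X_g$. This shows that $\Theta$ is bounded on $C$, and proves (1).

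If enough hyperplanes in $\Hy(a)$ cross $C$, then $\Xi_a$, and hence $\Psi_a$, varies on $C$ by more than the bound in (1). So $\psi_a$ is nonzero on $H$, and a power of $a$ lies in $H$ by Lemma \ref{l:components}(1). There are finitely many $H$--conjugacy classes of such $a$, so one exponent works for all of them.
\end{proof}

\begin{proposition}\label{p:Yconvex}
A saturated $X$--convex subgroup is $Y$--convex.
\end{proposition}

\begin{proof}
Let $C\subseteq X$ be a core of such a subgroup $H$, and let $\widehat C$ be the convex hull of its image in $Y$. If $H$ does not act cocompactly on $\widehat C$, then there are points $y\in X$ within $O(1)$ of $\widehat C$ for which $T=d(y,C)$ is arbitrarily large. Apply Lemma \ref{l:dichotomy} to $x_0=\pi_C(y)$ and $y$.

In case (a), note that $x_0\in[y,x]$ for every $x\in C$. Lemma \ref{l:down}(2), applied to the reversed ladder, gives $f=O(\log T)$ on $C$. Sublevel sets of $f$ are convex, so $f=O(\log T)$ on $\widehat C$. This contradicts $f(y)\ge T^\delta$.

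In case (b), at least $T^\delta/c$ hyperplanes in $\Hy_Y(s)$ cross $\widehat C$, and so separate points in the image of $C$. For large $T$, Corollary \ref{c:finite}(1) then gives $s\in\Sigma(H)$. So $H$ contains a power of $s$, and since $\psi_a(s)\ne0$ it contains a power of $a$. But then every hyperplane in $\Hy(a)$ crosses $C$, and none separates $x_0$ from $y$. This is again a contradiction.
\end{proof}

\section{Existence of saturated subgroups}\label{s:exist}

For $a\in\cA$, the kernel of the action of $Z(a)$ on the finite set $\langle a\rangle\backslash\Hy(a)$ is $Y$--convex, so it is separable in $G$. Fix a finite-index normal subgroup $G'\le G$ so that $G'\cap Z(a)$ lies in this kernel for every $a\in\cA$.

If $h\in G'\cap Z(a)$ and $w\in\Hy(a)$, then $hw=a^kw$ for some $k$. Since $\Xi_a$ is bounded on the carrier of $w$, we have $k=\psi_a(h)$. So if $\psi_a(h)=0$, then $h$ preserves both sides of every hyperplane in $\Hy(a)$.

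\begin{lemma}\label{l:combine}
Let $H\le G'$ and $K\le G$ be $X$--convex, and let $g\notin HK$. Suppose that $a\in\cA$ has no nontrivial power in $H$. Then there is a nontrivial power $t\in G'$ of $a$ so that $H_1=\langle H,t\rangle$ satisfies the following.
\begin{enumerate}
\item $H_1$ is $X$--convex.
\item $g\notin H_1K$.
\item Each element of $\Sigma(H_1)$ is $H_1$--conjugate to an element of $\Sigma(H)\cup\Sigma(\langle a\rangle)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $E_a\subseteq X_a$ and $o\in E_a$. Choose a core $C$ of $H$ containing $o$ and $go$, and a core $C_K$ of $K$ containing $o$. Let $B$ be the convex hull of the connected set $C\cup HE_a$. Every hyperplane of $B$ lies in $\Hy(C)$, or in $\Hy(b)$ for some $H$--conjugate $b$ of $a$.

Choose $L$ and $n$ so that Corollary \ref{c:finite}(2) holds for all translates of $C_K$ and $E_a$, all hyperplane carriers, and all the cores $X_b$ with $b\in\cA\cup\cS$. Then distinct conjugates $b,b'$ of $a$ satisfy
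\begin{equation}\label{e:overlap}
|\Hy(b)\cap\Hy(b')|<L.
\end{equation}
Let $\fw$ be the positive side of a hyperplane in $\Hy(a)$. Replacing $n$ by a multiple, assume that $a^n\in G'$ and $a^n\fw\subsetneq\fw$. For a large multiple $M$ of $n$, put
\[ t=a^{2M},\qquad \fw^+=a^M\fw,\qquad \fw^-=a^{-M}(X\smallsetminus\fw). \]
Only finitely many hyperplanes in $\Hy(a)$ cross $C$, by Corollary \ref{c:finite}(2). So the distance from $\fw^\pm$ to $C$ tends to infinity with $M$.

Call the $H$--translates of $\fw^\pm$ \emph{ends}, and call their bounding hyperplanes \emph{walls}. We say that $\fv=h\fw^\pm$ \emph{belongs to} $b=hah^{-1}$, and we put $t_\fv=ht^{\pm1}h^{-1}$. Let $\mathcal V(\fv)$ be the set of hyperplanes separating $C$ from the wall of $\fv$. It lies in $\Hy(b)$, because $hE_a$ meets both. Take $M$ so large that $|\mathcal V(\fv)|\ge3L$ and at least $L$ hyperplanes separate $\fw^+$ from $\fw^-$.

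By \eqref{e:overlap}, the wall of $\fv$ does not lie in $\Hy(b')$ for any other $H$--conjugate $b'$, so $\fv$ determines $b$. Since $\psi_a$ vanishes on $H$, the stabilizer in $H$ of each of $\fw^\pm$ is exactly $H\cap Z(a)$. Thus exactly two ends belong to each $b$.

\smallskip
\textbf{Claim 1.} \emph{Let $\fv$ belong to $b$, and let $u\in\Hy(B)\smallsetminus\Hy(b)$. If at least $2L$ hyperplanes in $\mathcal V(\fv)$ are transverse to $u$ or separate $u$ from $C$, then $b^nu=u$.}

If $u\in\Hy(C)$, no hyperplane separates $u$ from $C$. If $u\in\Hy(b')$, any hyperplane which does so lies in $\Hy(b')$. So by \eqref{e:overlap}, at least $L$ hyperplanes in $\Hy(b)$ cross the carrier of $u$, and the claim follows from the choice of $L$ and $n$.

\smallskip
\textbf{Claim 2.} \emph{If $\fv\ne\fv'$ are ends and $\fv$ belongs to $b$, then at least $L$ hyperplanes in $\Hy(b)$ separate $\fv$ from $\fv'$.}

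We may assume that $\fv'$ belongs to $b'\ne b$. Let $u$ be its wall. If $b^nu=u$, then $\Psi_b$ is unbounded on the carrier of $u$, so this carrier meets $X_b$ by Corollary \ref{c:BGI}. Since $X_b$ also meets $C$, it is crossed by all of $\mathcal V(\fv')$. Then $(b')^n\in Z(b)$, which is impossible for distinct conjugates. So by Claim 1, at least $L$ hyperplanes in $\mathcal V(\fv)$ have $u$ on the same side as $C$. These separate $u$ from $\fv$. By symmetry the wall of $\fv$ misses $\fv'$, and the claim follows.

\smallskip
We now prove (1). Let $w^\pm$ be the walls of $\fw^\pm$. A hyperplane of $B$ transverse to $w^+$ or $w^-$ either lies in $\Hy(a)$ or, by Claim 1, is preserved by $t$. So the convex subcomplexes $t(B\cap N(w^-))$ and $B\cap N(w^+)$ are crossed by the same hyperplanes. They share an edge of $E_a$, so
\begin{equation}\label{e:match}
t(B\cap N(w^-))=B\cap N(w^+).
\end{equation}

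Cut $B$ along the walls, and let $B_0$ be the closed piece containing $C$. A hyperplane separating a vertex of $B_0$ from $C$ lies in some $\Hy(b)$ and is not contained in an end. There are finitely many $H$--orbits of such hyperplanes, so they are within bounded distance of $C$. As $X$ is finite-dimensional, $B_0$ lies in a bounded neighborhood of $C$, and $H$ acts on it cocompactly.

Form the HNN extension of $H$ in which the stable letter $t$ centralizes $H\cap Z(a)$. Let $\mathcal T$ be its Bass--Serre tree, with base vertex $*$. The edges at $*$ correspond to the ends, with $\fv$ corresponding to the edge from $*$ to $t_\fv*$. Glue copies of $B_0$ along their walls in the pattern of $\mathcal T$, using \eqref{e:match}. The resulting complex maps equivariantly to $X$. By Claim 2 and \eqref{e:match}, this map identifies a neighborhood of each point with an open subset of a translate of $B$. So it is a local isometry for the CAT$(0)$ metrics, and hence an embedding onto a convex subcomplex of the subdivision of $X$ \cite[II.4.14]{BH}. Thus $H_1$ is this HNN extension, and is $X$--convex.

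For (2), suppose that $gK=hK$ with $h\in H_1$, and choose $h$ to minimize $d(*,h*)$. This distance is positive since $g\notin HK$. So $hC$ lies in an end $\fv$, belonging to $b$ say. The subcomplex $gC_K=hC_K$ contains $go\in C$ and $ho\in\fv$, so it is crossed by all of $\mathcal V(\fv)$. Therefore $b^n\in gKg^{-1}$, and $t_\fv^{-1}hK=gK$. But $t_\fv^{-1}h*$ is closer to $*$ than $h*$ is, a contradiction.

For (3), let $h\in H_1$ and $s\in\cS$ with $\varphi_s(h)\ne0$. We induct on the translation length of $h$ in $\mathcal T$. If it is zero, then $h$ is conjugate into $H$ and we are done. Otherwise conjugate $h$ and $s$ so that $*$ is on the axis of $h$. Let $\fv$ and $\fv'$ correspond to the forward and backward edges of the axis at $*$, with $\fv$ belonging to $b$. An axis of $h$ in $X$ crosses the walls of both ends, so the $h$--invariant subcomplex $X_s$ meets both ends. By Claim 2, $b^n\in Z(s)$. Hence
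\[ \varphi_s(h)=\varphi_s(t_\fv)+\varphi_s(t_\fv^{-1}h). \]
If the first term is nonzero, then $s\in\Sigma(\langle b\rangle)$. Otherwise apply induction to $t_\fv^{-1}h$, whose translation length is smaller.
\end{proof}

\begin{proposition}\label{p:saturate}
Let $H\le G'$ and $K\le G$ be $X$--convex, and let $g\notin HK$. There is a saturated $X$--convex subgroup $\widehat H$ with $H\le\widehat H\le G'$ and $g\notin\widehat HK$.
\end{proposition}

\begin{proof}
Let $\cA(H)\subseteq\cA$ be the set of $X$--simple elements of the groups $A(s)$, for $s\in\Sigma(H)$. By Corollary \ref{c:finite}(1), it is a finite union of $H$--conjugacy classes. We induct on the number of these classes whose elements have no nontrivial power in $H$. If there are none, then $H$ is saturated by Lemma \ref{l:components}.

Otherwise choose $a$ in such a class, with $a\in A(s_0)$ and $s_0\in\Sigma(H)$. Let $H_1$ be given by Lemma \ref{l:combine}. If $s\in\Sigma(\langle a\rangle)$, then $A(s)\le A(a)\le A(s_0)$. So every element of $\cA(H_1)$ is $H_1$--conjugate into $\cA(H)$. Since $H_1$ contains a power of $a$, the number of classes being counted has decreased.
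\end{proof}

\section{Application to virtual specialness}\label{s:VS}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $X$ be a cubulation of $G$, which we may assume is infinite. After passing to a finite-index subgroup, $G$ acts freely and cocompactly on some $Y$ with special quotient. Then $G$ is torsion-free, so it acts freely on $X$. By Theorem \ref{t:criterion}, we must show that $HK$ is separable for all $X$--convex $H$ and $K$. Subdividing $X$ does not affect this, so the standing assumptions hold. The set $HK$ is a finite union of sets $h(H\cap G')(K\cap G')k$, so we may assume $H,K\le G'$.

Let $g\notin HK$. Proposition \ref{p:saturate} gives a saturated $X$--convex subgroup $\widehat H\ge H$ with $g\notin\widehat HK$. Applying it again to $g^{-1}\notin K\widehat H$ gives a saturated $X$--convex subgroup $\widehat K\ge K$ with $g\notin\widehat H\widehat K$. Both subgroups are $Y$--convex by Proposition \ref{p:Yconvex}. By Theorem \ref{t:criterion} applied to $Y$, the set $\widehat H\widehat K$ is separable. It contains $HK$ and not $g$, as required.
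\end{proof}

\begin{proof}[Proof of Corollary \ref{c:RH}]
Let $X$ be a cubulation of $G$. Each $P\in\mathcal P$ has a core in $X$, by a theorem of Sageev and Wise \cite[Theorem 1.1]{SW}. If (1) holds, then the action of $P$ on its core is virtually special by Theorem \ref{t:main}, and Theorem \ref{t:Reyes} gives (3). Clearly (3) implies (2). If (2) holds, take $X$ virtually special. Specialness passes to the domain of a local isometry \cite{HW08}, so the cores give (1).
\end{proof}

\section{Cubical coarse median structures}\label{s:median}

\begin{proof}[Proof of Theorem \ref{t:median}]
Call the cubulations $X$ and $Y$. By Theorem \ref{t:main}, we may pass to a finite-index subgroup for which the standing assumptions hold. By hypothesis the $X$--simple and $Y$--simple elements coincide, so $\varphi_s=\psi_s$ for all $s$. By Lemma \ref{l:components}(1) every $X$--convex subgroup is saturated, and so is $Y$--convex by Proposition \ref{p:Yconvex}. The converse follows by symmetry.
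\end{proof}

\begin{proof}[Proof of Corollary \ref{c:RACG}]
The first assertion implies the second by \cite[\S3]{FLS}. Let $X$ be a cubulation of a right-angled Coxeter group $W$. Convexity of a subgroup is equivalent to quasiconvexity for the coarse median \cite[\S2]{FLS}, so the restrictions in question determine which subgroups of virtually abelian parabolic subgroups are $X$--convex. By Theorem \ref{t:median}, it suffices to show that this information determines all $X$--convex cyclic subgroups.

Let $G\le W$ be a compact special normal subgroup of finite index, and let $A$ be a maximal abelian subgroup of $G$. We must identify the $X$--simple elements of $A$. By \cite[Theorem 6.8.2]{Krammer}, there is a parabolic subgroup $W_1\times\dots\times W_k\times D$ of $W$ so that $A$ is commensurable with $\langle c_1\rangle\times\dots\times\langle c_k\rangle\times D$. Here $D$ is a parabolic product of infinite dihedral groups, each $W_i$ is infinite, irreducible and not dihedral, and $c_i\in W_i$ has infinite order. Finite-index subgroups of $W_i$ have trivial center \cite{Qi}.

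The centralizer in $A$ of $G\cap\prod_jW_j$ is therefore commensurable with $D$, and the centralizer in $A$ of $G\cap\prod_{j\ne i}W_j$ is commensurable with $\langle c_i\rangle\times D$. These groups are $X$--convex by Lemma \ref{l:product}(2). By Lemma \ref{l:components}, the $X$--simple elements of $A$ are, up to powers, those in $D$ together with exactly one element $c_i^{n_i}d_i$ for each $i$, where $n_i\ne0$ and $d_i\in D$ is a translation.

Some element of $D$ inverts all translations of $D$. Conjugating by it shows that $\langle c_i^{n_i}d_i^{-1}\rangle$ is also $X$--convex, so $d_i=1$ by uniqueness. Thus the $X$--simple elements of $A$ with no power in $D$ are independent of $X$, which completes the proof.
\end{proof}

\end{document}
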